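\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\htwo}{\mathbb H^2}
\newcommand{\ve}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Properly embedded minimal surfaces with arbitrary conformal structure in $\htwo\times\R$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every open Riemann surface admits a proper conformal minimal embedding into $\htwo\times\R$. For a compact Riemann surface with finitely many punctures, the embedding can be taken with finite total curvature. In particular, there are embedded examples with finite total curvature of any genus and with any number of ends, including one or two.
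\end{abstract}

\section{Introduction}

Alarc\'on and L\'opez~\cite{AL} proved that every open Riemann surface admits a proper conformal minimal immersion into $\R^3$. Embedded surfaces are far more rigid. By the classification of Meeks, P\'erez and Ros~\cite{MPR}, for instance, neither the disk nor the thrice punctured sphere is conformal to a properly embedded minimal surface of $\R^3$.

In $\htwo\times\R$ the topological restrictions have been removed one after another. Hauswirth~\cite{H} found analogues of Riemann's examples, and Morabito and Rodr\'\i guez~\cite{MoR} and Pyo~\cite{P} embedded spheres with $k\geq2$ punctures. Rodr\'\i guez~\cite{R} obtained genus zero examples with any finite or countable number of limit ends. Mart\'\i n and Rodr\'\i guez~\cite{MR} realized the topology of every non-simply connected planar domain. Finally, Coskunuzer~\cite{Cos} proved a conjecture of Ros by realizing every open orientable surface. These results do not prescribe the conformal structure, although the examples of~\cite{MR} can be made parabolic, like the entire graphs of Collin and Rosenberg~\cite{CoR}. This leaves the question of which \emph{Riemann} surfaces occur.

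For finite total curvature, even the topological question has remained open. A complete minimal surface with finite total curvature is conformally a finitely punctured compact Riemann surface (see~\cite{HR}). Mart\'\i n, Mazzeo and Rodr\'\i guez~\cite{MMR} constructed embedded examples of each genus with a large number of ends, and suggested that the genus might force a lower bound on that number. Castro-Infantes and Manzano~\cite{CM} gave Alexandrov-embedded examples of genus one with $k\geq3$ ends. Recently Castro-Infantes and Rodr\'\i guez~\cite{CR} asked for the least possible number of ends; they expect examples of positive genus with one or two ends.

We show that there is no restriction in either problem, topological or conformal.

\begin{theorem}\label{th:finite}
Let $M$ be the complement of a nonempty finite set in a compact Riemann surface. Then there exists a proper conformal minimal embedding $M\to\htwo\times\R$ with finite total curvature.
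\end{theorem}

\begin{theorem}\label{th:general}
Every open Riemann surface admits a proper conformal minimal embedding into $\htwo\times\R$.
\end{theorem}

All surfaces are connected. In Theorem~\ref{th:general} the genus may be infinite and the space of ends is arbitrary. In both theorems the second fundamental form is bounded by a universal constant. We do not claim that the ends in Theorem~\ref{th:finite} are asymptotic to vertical planes, and we have no bound for the total curvature in terms of the topology.

The height function of our surfaces is the imaginary part of a holomorphic function $W$ on $M$, so the conformal structure never changes during the construction. Near a simple critical point of $W$ which is far from the others, the surface resembles the Scherk graph over an ideal square. We place the topology of $M$ in finite towers of such graphs, and solve the period problem by moving critical values of $W$. The remaining critical points cannot be controlled, but we show that the rest of the surface consists of graphs over disjoint convex domains, wherever these points lie.

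Several ideas come from earlier work. The splitting of a horizontal catenoid into two Scherk graphs, described in~\cite{MMR,CR}, is the prototype of our towers. The exponential estimates are of the kind used in~\cite{HTTW,HR}, and Lemma~\ref{lem:convex} adapts an argument of Hauswirth, Rosenberg and Spruck~\cite{HRS}. Fixing the conformal structure by means of Runge's theorem follows~\cite{AL}, and simple exhaustions~\cite{FMM} were used for the topological problem in~\cite{MR,Cos}. For the related problem of constructing harmonic maps from punctured surfaces to $\htwo$, see Huang~\cite{Hu} and Li, Liu and Xu~\cite{LLX}.

\section{Preliminaries}

We denote by $G$ the group of orientation preserving isometries of $\htwo$. An \emph{ideal square} is a regular ideal quadrilateral, and the \emph{midpoint} of a side is its closest point to the center.

\subsection{Minimal surfaces and the sinh-Gordon equation}

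Let $W=s+it$ be a nonconstant holomorphic function on a Riemann surface $M$, with critical set $Z(W)$. The symbols $\Delta$, $\nabla$ and $\dist_W$ refer to the flat metric $|dW|^2$. A \emph{solution} for $W$ is a function $\omega$ on $M-Z(W)$ such that
\begin{equation}\label{eq:sg}
\Delta\omega=\sinh\omega\cosh\omega,
\end{equation}
and such that each critical point has a \emph{sign} $\sigma=\pm1$ for which $\beta=\sigma\omega+\log|W'|$ is smooth near that point. Here $W'$ is the derivative in a local coordinate $z$, in which \eqref{eq:sg} reads $4\Delta_z\beta=e^{2\beta}-|W'|^4e^{-2\beta}$.

Equation \eqref{eq:sg} is the integrability condition of the system
\begin{equation}\label{eq:frame}
dF=\cosh\omega\,ds\,e_1+\sinh\omega\,dt\,e_2,\qquad
De_1=(\omega_s\,dt-\omega_t\,ds)\,e_2,
\end{equation}
for a map $F$ into $\htwo$ and a positive orthonormal frame $e_1,e_2$ along it. After rotating the frame by the angle $\sigma\arg W'$, the system extends smoothly across each critical point. Thus $F$ is defined on the universal cover of $M$, uniquely up to $G$, and it has a \emph{holonomy} $\pi_1(M)\to G$. The map $X=(F,t)$ is a conformal minimal immersion (see~\cite{HST,HR}). Its metric is $\cosh^2\omega\,|dW|^2$, the vertical component of its unit normal is $\nu=\tanh\omega$, and its Gauss curvature satisfies
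\begin{equation}\label{eq:K}
-K\,dA=\left(\sinh^2\omega+|\nabla\omega|^2\cosh^{-2}\omega\right)ds\,dt .
\end{equation}

\begin{lemma}\label{lem:decay}
\begin{itemize}
\item[(i)] Suppose $W$ maps a domain $O$ properly onto a disk of radius $\varrho\geq2$ centered at $W(x)$, $x\in O$. Two solutions on $O$ with the same signs satisfy $|\omega-\omega'|(x)\leq Ce^{-\varrho/2}$. If $O$ contains no critical points, then $(|\omega|+|\nabla\omega|)(x)\leq Ce^{-\varrho/2}$. The constant $C$ is universal.
\item[(ii)] Let $W_k\to W$ locally uniformly and let $\omega_k$ be a solution for $W_k$. Suppose that near each point of $Z(W)$ all critical points of all the $W_k$ have the same sign. Then a subsequence converges smoothly, together with the functions $\beta_k$, to a solution for $W$ with these signs.
\end{itemize}
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{eq:diff}
\Delta(\omega-\omega')=\cosh(\omega+\omega')\sinh(\omega-\omega'),
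\end{equation}
so $y=|\omega-\omega'|$ satisfies $\Delta y\geq\sinh y$. For $a\leq1$, the function $\log\big(32a^2(a^2-|\zeta|^2)^{-2}\big)$ satisfies the opposite inequality on $\{|\zeta|<a\}$ and is infinite on the boundary. Pulling it back by $W$, we get $y\leq4$ over the concentric disk of radius $\varrho-1$. Since $\Delta y\geq y$, comparison with the Bessel function $I_0$ gives $y(x)\leq4/I_0(\varrho-1)$. If there are no critical points, take $\omega'=0$ and use interior estimates. This proves (i).

In (ii), the same barrier bounds $\omega_k$ locally on $M-Z(W)$. So $\beta_k$ is bounded on small circles around the points of $Z(W)$. Inside them $\beta_k$ is bounded above, being subharmonic where $e^{\beta_k}>|W_k'|$. Then $\Delta_z\beta_k$ is bounded above, so $\beta_k$ is bounded below. Elliptic estimates finish the proof.
\end{proof}

\subsection{Complete multigraphs}

Since $\nu$ is a Jacobi function, a minimal surface is stable where $\nu>0$. If $\nu>0$ on a relatively compact intrinsic ball of radius $1$, then the second fundamental form is bounded by a universal constant on the ball of radius $1/2$, by~\cite{RST}. Harnack's inequality then bounds the intrinsic gradient of $\log\nu$ at the center.

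The following result is due to Wan~\cite{Wan} and Wan and Au~\cite{WA}. See also~\cite{LM}, where it is stated for arbitrary open Riemann surfaces.

\begin{theorem}[\cite{Wan,WA}]\label{th:wan}
For each nonconstant $W$ there is a unique solution $\omega_+$ with all signs positive such that $e^{2\omega_+}|dW|^2$ is a complete metric on $M$. If $Z(W)\neq\emptyset$, then $\omega_+>0$.
\end{theorem}

We set $\nu_+=\tanh\omega_+$. This function is smooth, equals $1$ on $Z(W)$, and satisfies $\Delta\nu_+\leq\nu_+$ by \eqref{eq:sg}.

\begin{lemma}\label{lem:plus}
Suppose $M$ is covered by the disk and $Z(W)\neq\emptyset$. Then $\omega_+$ depends continuously on $W$. Moreover, for a universal constant $\delta_0\in(0,1)$,
\[
\nu_+(x)\geq\frac12\exp\left(-\frac{\dist_W(x,Z(W))}{2\delta_0}\right).
\]
\end{lemma}

\begin{proof}
The complete metric $\frac14e^{2\omega_+}|dW|^2$ has curvature $e^{-4\omega_+}-1\geq-1$. By Yau's Schwarz lemma~\cite{Y} it dominates the Poincar\'e metric of $M$. Hence the limits given by Lemma~\ref{lem:decay}(ii) are complete, and continuity follows from uniqueness.

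The minimal immersion of the universal cover defined by $\omega_+$ is complete, so $\log\nu_+$ has universally bounded intrinsic gradient. Where $\nu_+\leq1/2$, the induced metric is at most $\frac43|dW|^2$. The inequality follows by integrating along a path from $x$ to $Z(W)$, up to the first point where $\nu_+\geq1/2$.
\end{proof}

For $W=z^2$ on $\C$ we write $\omega_S=\omega_+$ and $F_S=F$. This is the \emph{Scherk graph}. By~\cite{HTTW}, $F_S$ is a diffeomorphism onto the interior of an ideal quadrilateral. By uniqueness, $z\mapsto iz$ and $z\mapsto i\bar z$ induce isometries, so the quadrilateral is a square. Lemma~\ref{lem:decay}(i), the system \eqref{eq:frame} and these symmetries give the following description. On each of the four half-planes forming $\{t\neq0\}$, the curves $s\mapsto F_S(s+it)$ converge smoothly as $|t|\to\infty$ to a side, parametrized by arc length from its midpoint. On each of the four half-planes forming $\{s\neq0\}$, the map $F_S$ tends to a vertex as $|s|\to\infty$.

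\subsection{Multigraphs with boundary in vertical planes}

\begin{lemma}\label{lem:convex}
Let $X=(F,t):M\to\htwo\times\R$ be a complete minimal immersion and $D\subset M$ a smoothly bounded domain. Suppose that $F$ maps each component of $\partial D$ into a geodesic, and that $\nu>0$ on the $1$-neighborhood of $D$. Then $F$ is injective on $D$, and $F(D)$ is convex.
\end{lemma}

\begin{proof}
Call a path in $D$ a segment if $F$ maps it bijectively onto a geodesic segment. It suffices to show that any two points are joined by a segment. By connectedness, it is enough to prove that this relation is transitive.

Let $x_0x_1$ and $x_1x_2$ be segments, with non-collinear images, such that $x_0$ is not joined to $x_2$. We may assume that $x_2$ is the first point of $x_1x_2$ with this property. Let $\mathcal T$ be the triangle with vertices $F(x_i)$, and $I$ its side from $F(x_0)$ to $F(x_2)$. The segments from $x_0$ define a branch $\Psi:\mathcal T-I\to D$ of $F^{-1}$. It extends near both endpoints of $I$. Let $q$ be the first point of $I$ near which it does not extend with values in $D$. Take Fermi coordinates $(\xi,y)$ along $I$, with $q=(0,0)$ and $y\geq0$ on $\mathcal T$, and put $c(y)=\Psi(0,y)$.

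We claim that $\nu(c(y))\to0$ as $y\to0$. Otherwise the curvature estimate extends $\Psi$ to a disk around $q$, with values in $M$, and then $\Psi(q)\in\partial D$. The corresponding geodesic through $q$ cannot enter the interior of $\mathcal T$, so it contains $I$. Then $\Psi$ maps points of $I$ before $q$ to $\partial D$, which is absurd.

Consider intrinsic disks of a small fixed radius around $c(y)$, translated vertically to height zero. On any limit of them as $y\to0$, the function $\nu\geq0$ has a zero, so it vanishes identically. The limit thus lies in the vertical plane over a geodesic through $q$. This geodesic contains $I$. Indeed, otherwise we could follow the level curves of $t$ from $c(y)$ into $\Psi(\mathcal T-I)$, and find an interior point of $\mathcal T$ where $\nu\circ\Psi=0$.

Consequently $t$ is monotone along $c$ for small $y$. It is unbounded, since otherwise $c$ would converge to a point of $\overline D$ where $\nu=0$. Say $t\to+\infty$. A uniform neighborhood of the end of $c$ is then a horizontal graph $y=Y(\xi,t)$, for $|\xi|<\xi_0$ and $t>t_0$, with $Y\to0$ as $t\to+\infty$. Since $\nu\neq0$, we have $Y_t<0$ everywhere, and so $Y>0$. Hence this graph lies in $\Psi(\mathcal T-I)$, and $t\circ\Psi$ is unbounded near each point $(\xi,0)$ with $|\xi|<\xi_0$. This contradicts the choice of $q$.
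\end{proof}

\subsection{Holomorphic approximation}

We will use three known theorems. See~\cite{FFW} for a survey.

\begin{theorem}\label{th:approx}
\begin{itemize}
\item[(i)] \emph{(Royden~\cite{Roy})} Let $K$ be a compact subset of a compact Riemann surface, and $Y$ a finite set outside $K$ meeting every component of its complement. Let $f$ be meromorphic near $K$. Then there are global meromorphic functions $g$, with no poles outside $K\cup Y$, such that $g-f$ is holomorphic and arbitrarily small on $K$, and vanishes to any given order at finitely many given points of $K$.
\item[(ii)] \emph{(Mergelyan; see~\cite[Section 4]{FFW})} Let $K$ be a finite union of disjoint closed disks in a Riemann surface and of disjoint smooth arcs attached transversally to them at their endpoints. A smooth map from $K$ to an open Riemann surface, holomorphic near the disks, is a $C^1(K)$ limit of maps which are holomorphic near $K$ and agree with it at the centers of the disks.
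\item[(iii)] \emph{(Scheinberg~\cite{Sch})} Let $E$ be a closed subset of an open Riemann surface $M$ which is covered by pairwise disjoint open sets of finite genus. Suppose that its complement in the one-point compactification of $M$ is connected and locally connected. Then every function holomorphic near $E$ is a uniform limit on $E$ of functions holomorphic on $M$.
\end{itemize}
\end{theorem}

Statement (ii) reduces to the case of functions by embedding the target in $\C^3$ and using a holomorphic retraction of a neighborhood onto it.

\section{Proof of Theorem~\ref{th:finite}: finite total curvature}\label{sec:finite}

We first describe two configurations of ideal squares, modelling an annulus and a one-holed torus. Then we prove that a suitable family of holomorphic functions containing these models yields a properly embedded minimal surface. Finally we construct such functions. Everything before Subsection~\ref{sub:end} will also be used for Theorem~\ref{th:general}.

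\subsection{Construction of the configurations}

Fix $n\in\{2,3\}$. In the disk model, let $p_{k,l}\in\partial_\infty\htwo$ be the point of argument $l\pi/2+k\pi/10$, for $1\leq k\leq n$ and $l\in\mathbb Z/4$. For $k<n$ we will choose a point $x_{k,l}$ on the short arc between $p_{k,l}$ and $p_{k+1,l}$. Let $\mathcal P$ be the set of all these $8n-4$ points. We call $p_{k,l}$ positive if $l$ is even and negative if $l$ is odd, and we use the opposite rule for $x_{k,l}$.

We describe a system of complete geodesics, called \emph{chords}, which changes with time. The initial chords are $p_{1,0}p_{1,1}$, $p_{1,2}p_{1,3}$ and all the $x_{k,l}p_{k+1,l}$. A \emph{move} $v$ replaces two opposite sides of an ideal square $Q_v$ by the other two. We use two kinds of moves.
\begin{itemize}
\item The $k$-th \emph{flip} uses the square $p_{k,0}p_{k,1}p_{k,2}p_{k,3}$.
\item The \emph{slide} $(k,l)$ uses the square $p_{k,l}\,x_{k,l}\,p_{k+1,l}\,q$, where the \emph{pivot} $q$ is the point currently joined to $p_{k,l}$. The condition that this be an ideal square defines $x_{k,l}$. The new chords are $p_{k+1,l}\,q$ and $p_{k,l}x_{k,l}$.
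\end{itemize}
We perform the $n$ flips in order. Between the $k$-th flip and the next one we perform the slides $(k,0),(k,2),(k,1),(k,3)$, in this order. These $5n-4$ moves take place at increasing times $t_v\in(-1/2,1/2)$.

At any time the chords match the positive points with the negative ones. They are pairwise disjoint, and those not involved in a move are disjoint from its square. Indeed, all chords but two join consecutive points of $\mathcal P$. The remaining two join a point with second index $l$ to one with index $l+1$, and a point with index $l+2$ to one with index $l+3$, for some $l$.

For each $p\in\mathcal P$ take a copy of the half-plane $\{s\geq0\}$ or $\{s\leq0\}$, according to the sign of $p$. Glue the boundary points at height $t$ of two copies when their labels are joined by a chord at time $t$. We get a Riemann surface $S_n$ on which $s+it$ is a branched covering of $\C$ of degree $4n-2$, with a simple critical point for each move. Thus $\chi(S_n)=2-n$. The ends of $S_n$ correspond to the cycles formed by the initial and final chords together. There are two such cycles for $n=2$ and one for $n=3$. So $S_n^0=S_n\cap\{|s|,|t|\leq1\}$ is an annulus for $n=2$ and a one-holed torus for $n=3$.

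The surface $S_n$ retracts onto the graph $\Gamma_n=\{s=0\}$. Its vertices are the moves and its edges are the chords. We call its unbounded edges \emph{rays}, and we put $\Gamma_n^0=\Gamma_n\cap S_n^0$. Consecutive flips are joined by two paths of three edges. These form the $n-1$ \emph{loops} of $\Gamma_n$.

We parametrize each chord $\gamma$ by arc length, from its negative to its positive endpoint, and choose numbers $a_v$ so that $\gamma(a_v)$ is the midpoint of $\gamma$ in $Q_v$ whenever $\gamma$ is a side of $Q_v$. This is possible provided that, in each loop, the sum of the displacements between successive midpoints is the same along the two paths. That holds because the rotation by $\pi$ exchanges the two paths and preserves signs.

For each move $v$, identify a neighborhood of its critical point with a disk in the $z$-plane by $s+it=it_v+z^2$. The four half-planes of $\{\re z^2\neq0\}$ are then labelled by the vertices of $Q_v$. There is a sign $\sigma_v$ such that the solution $\sigma_v\omega_S$ defines a map $F_v$ onto the interior of $Q_v$ which tends, on each of these half-planes, to its label.

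We call the slides $(k,0),(k,2),(k,1)$ \emph{active}. Let $b=(b_v)$ be real numbers, with $b_v=0$ unless $v$ is active, and let $b^k\in\R^3$ collect the three active numbers of the $k$-th loop. Write this loop as $v_0,\gamma_1,v_1,\ldots,\gamma_6,v_6=v_0$, where $v_0$ is the $k$-th flip, and set
\[
H_k(b^k)=\tau_{\gamma_1}(b_{v_1}-b_{v_0})\cdots\tau_{\gamma_6}(b_{v_6}-b_{v_5})\in G .
\]
Here $\tau_\gamma(c)=\exp(c\,\xi_\gamma)$ is the translation by $c$ along $\gamma$.

\begin{lemma}\label{lem:H}
$H_k(0)$ is the identity, and $H_k$ is a diffeomorphism near $0$.
\end{lemma}

\begin{proof}
The derivative at $0$ with respect to $b_{v_i}$ is $\xi_{\gamma_i}-\xi_{\gamma_{i+1}}$. For a slide, these two chords both start or both end at the pivot. So the derivative is a nonzero parabolic Killing field fixing the pivot $q$. In the half-plane model it is a multiple of $(\zeta-q)^2\partial_\zeta$. The three active slides have distinct pivots, so the three fields are linearly independent.
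\end{proof}

\subsection{Towers of Scherk graphs}

\begin{definition}\label{def:tower}
A \emph{tower} of a holomorphic function $W=s+it$ on $M$ is a domain $U\subset M$ which $W$ maps properly onto a domain $\Lambda=\{|s|<\lambda(t)\}$, with the combinatorics of $S_2$ or $S_3$. This means the following. There is one simple critical point $z_v\in U$ for each move, at increasing heights, and no other. The \emph{sheets} of $U$ to the right and to the left of all the critical values are labelled by the positive and negative points of $\mathcal P$, respectively. At regular heights, the level arcs of $t$ join the sheets as the corresponding chords join the points.

Given $\ve>0$, the tower is \emph{admissible}, with size $T$ and parameter $b$, if for some $R\in[\sqrt T,T]$:
\begin{itemize}
\item[(T1)] $\Lambda$ contains $\{|s|\leq R+\sqrt{T+|t|}\}$;
\item[(T2)] $|W(z_v)-(a_v+b_v+iTt_v)|\leq\ve$ for every $v$;
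\item[(T3)] each $z_v$ is interior to a compact domain $B_v\subset U\cap\{|s|\leq R-2\}$, on whose boundary
\[
|W-W(z_v)|\geq\sqrt T\quad\mbox{and}\quad \dist_W(\cdot,Z(W))\leq\delta_0|W-W(z_v)|.
\]
\end{itemize}
\end{definition}

The last inequality involves critical points outside $U$. They will confine the effect of the negative signs to the sets $B_v$. We regard the loops of $\Gamma_n$ as loops in $U$.

\begin{proposition}\label{prop:tower}
There are $r,\ve\in(0,1)$ and $T_0\geq49$ such that each $H_k$ is a diffeomorphism on the ball of radius $3r$, and the following holds for every admissible tower with $T\geq T_0$ and all $|b^k|\leq r$.
\begin{itemize}
\item[(a)] Let $\omega$ be a solution on $U\cap\{|t|<T\}$ with signs $\sigma_v$. The suitably normalized holonomy of the $k$-th loop is $H_k(\tilde b^k)$, where $|\tilde b^k-b^k|\leq r$ and $\tilde b^k$ depends continuously on $(W,\omega)$.
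\item[(b)] Let $\omega$ be a solution on $U$ with signs $\sigma_v$ and trivial holonomy. Then there are pairwise disjoint closed half-planes $\Pi_p\subset\htwo$, $p\in\mathcal P$, and unit speed geodesics $n_p$ entering $\Pi_p$ orthogonally at time $0$, with these properties.
\begin{itemize}
\item[1.] On the band $R-2\leq|s|\leq R+2$ of the sheet $p$, the map $F$ is within $1/100$ of $n_p(|s|-R)$. The preimage of $\ell_p=\partial\Pi_p$ in this band is a smooth graph $c_p$ over the $t$-axis.
\item[2.] On the closed region $\Sigma\subset U$ bounded by the curves $c_p$, the map $X$ is injective, its second fundamental form is universally bounded, and $F$ omits the interior of every $\Pi_p$.
\end{itemize}
\end{itemize}
\end{proposition}

\begin{proof}
Consider a sequence of towers and solutions with $T\to\infty$, $\ve\to0$ and $b$ convergent. The equation $W=W(z_v)+z^2$ identifies a neighborhood $O_v$ of $z_v$ with $\{|z|^2<\sqrt T\}$, compatibly with the labels. By Lemma~\ref{lem:decay}(i), $\omega-\sigma_v\omega_S\to0$ on compact sets. Let $\Phi_v\in G$ take the position and frame of $F_v$ at $0$ to those of $F$ at $z_v$. Then $\Phi_v^{-1}F\to F_v$ smoothly on compact subsets of the $z$-plane.

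Let $d$ be the flat distance to the set of the points $z_v$. Where $|s|\leq R+2$ and $d\geq2$ (and $|t|\leq T/2$ in case (a)), Lemma~\ref{lem:decay}(i) and (T1) give
\begin{equation}\label{eq:small}
|\omega|+|\nabla\omega|\leq C\big(e^{-d/2}+e^{-\sqrt{T+|t|}/4}\big).
\end{equation}
The distance to $z_v$ is at least $|W-W(z_v)|$, and at least $\sqrt T$ outside $O_v$. Hence, along any horizontal or vertical segment in this region on which $d\geq L$,
\begin{equation}\label{eq:int}
\int(|\omega|+|\nabla\omega|)\leq Ce^{-L/4}+o(1).
\end{equation}
By \eqref{eq:frame}, for large $L$ the map $F$ and its frame are almost constant along such vertical segments, and horizontal ones are mapped to curves of small total curvature.

Let $\gamma$ be a side of $Q_v$. It follows that $F(s+it)$ is close to $\Phi_v\gamma(s-b_v)$ on the level arcs corresponding to $\gamma$, uniformly for bounded $s$ and for heights far from the moves involving $\gamma$. If $\gamma$ joins $v$ to $v'$, we obtain
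\[
\Phi_v^{-1}\Phi_{v'}\longrightarrow\tau_\gamma(b_{v'}-b_v).
\]
Normalize $\Phi_{v_0}$ to be the identity at the $k$-th flip $v_0$. Then the holonomy of the $k$-th loop tends to $H_k(b^k)$. This proves (a) for any fixed small $r$, once $\ve$ and $1/T_0$ are small enough.

It remains to prove that (b) eventually holds along the sequence if in addition $b\to0$ and the holonomy is trivial. We may then assume that every $\Phi_v$ tends to the identity. Take any sequence of heights and translate them to zero. Along a subsequence, $X$ converges smoothly, on the sets where $s$ and the new height are bounded, to an \emph{embedding}. The limit consists either of the vertical planes over the chords present at some time, or of the Scherk graph over some $Q_v$ and the vertical planes over the other chords present at time $t_v$. In the sheet $p$, its level curves tend to $p$.

Fix $L$ so large that the level arcs $L\leq|s|\leq R+2$ are mapped by $F$ to curves of total curvature less than $1/10$. We call these curves outer arcs. The distance to a point or to a geodesic of $\htwo$ is convex. Therefore, along a curve, the angle between the tangent and the gradient of that distance increases by at most the total curvature. In particular the outer arcs are embedded quasi-geodesics with uniform constants. It follows that
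\begin{equation}\label{eq:top}
F(x)\to p\quad\mbox{if $x$ lies in the sheet $p$ and }R+2\geq|s(x)|\to\infty .
\end{equation}

Suppose $X$ identifies pairs of distinct points of $\{|s|\leq R+2\}$ along a subsequence. The two points have the same height. If $s$ is unbounded on one of them, \eqref{eq:top} puts both on the same outer arc, which is impossible. If $s$ is bounded on both, they converge to the same point of the limit embedding, and this contradicts smooth convergence. So $X$ is eventually injective on $\{|s|\leq R+2\}$. The curvature bound follows from \eqref{eq:K}, \eqref{eq:small}, the Gauss equation and the convergence to $F_v$.

Let $n_p$ be tangent at time $0$ to the outer arc of height zero of the sheet $p$, at the point $|s|=R$ and in the direction of increasing $|s|$. This defines $\Pi_p$. As $R\to\infty$, \eqref{eq:small} and \eqref{eq:int} show that $F$ is uniformly $C^1$-close to $n_p(|s|-R)$ on the band, which gives item 1. Every outer arc of the sheet $p$ crosses $\ell_p$ almost orthogonally. By the remark on angles, it meets $\ell_p$ only once, and $\Pi_p$ shrinks to $p$. So the $\Pi_p$ are eventually disjoint. By \eqref{eq:top}, the only points of $\{|s|\leq R+2\}$ mapped into $\Pi_p$ are those of the sheet $p$ on or beyond $c_p$. This gives item 2.
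\end{proof}

From now on $r$, $\ve$ and $T_0$ are fixed.

\subsection{Passing to the minimal surface}

\begin{proposition}\label{prop:main}
Let $M$ be an open Riemann surface covered by the disk. Let $\{W_b\}$ be a continuous family of holomorphic functions on $M$, each with a nonempty finite or countable family of pairwise disjoint admissible towers $U_1,U_2,\ldots$ Here $b$ gives the parameters of the towers and ranges over a product of closed balls of radius $r$ in $\R^3$, one for each loop. Assume that:
\begin{itemize}
\item[(i)] the sizes $T_j\geq T_0$ do not depend on $b$, and $\sum_je^{-\sqrt{T_j}/2}\leq1/22$;
\item[(ii)] the labelled towers vary continuously with $b$ and the sets $B_v$ are fixed; the $U_j$ stay in a fixed locally finite family of sets, and each $U_j\cap\{|t|<T_j\}$ stays in a fixed compact set;
\item[(iii)] the loops of the towers normally generate $\pi_1(M)$.
\end{itemize}
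Then, for some $b$, there is a solution for $W_b$ with trivial holonomy such that $X:M\to\htwo\times\R$ is a proper embedding. Its second fundamental form is universally bounded.
\end{proposition}

\begin{proof}
\emph{Step 1: solutions with mixed signs.} Exhaust $M$ by smooth compact domains $\Omega_m$ whose interiors contain the compact sets in (ii) for $j\leq m$. Let $Z_m$ be the set of points $z_v$ of the first $m$ towers with $\sigma_v=-1$. We look for a solution $\omega$ for $W=W_b$ on $\Omega_m$ which has negative sign exactly at $Z_m$ and equals $\omega_+$ on $\partial\Omega_m$.

Write $\omega=\omega_+-2\mathcal G+\varphi$, where $\mathcal G$ is the sum of the Green functions of $\Omega_m$ with singularities $-\log|z|$ at $Z_m$. Then \eqref{eq:sg} becomes
\[
\Delta_z\varphi=\alpha_1e^{2\varphi}-\alpha_2e^{-2\varphi}-\alpha_3,\qquad\varphi|_{\partial\Omega_m}=0,
\]
with smooth coefficients and $\alpha_1,\alpha_2\geq0$. The coefficients are continuous in $b$ by Lemma~\ref{lem:plus}. The right-hand side is nondecreasing in $\varphi$, so there is a unique solution, and it depends continuously on $b$.

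We claim that, outside the union of all the sets $B_v$,
\begin{equation}\label{eq:pos}
\omega\geq\omega_+-\nu_+/2>0 .
\end{equation}
By \eqref{eq:diff} and the maximum principle, $y=\omega_+-\omega$ is nonnegative. So $\Delta y\geq y$ away from $Z_m$, and $y=-2\log|z|+O(1)$ at the points of $Z_m$. For $z_v\in Z_m\cap U_j$ put
\[
\mu=|W-W(z_v)|,\qquad \eta_v=e^{-\sqrt{T_j}/2},
\]
and let $K_0$ be the modified Bessel function. The function $K_0(\mu)$ solves $\Delta u=u$ on $M$ away from its poles, and equals $-2\log|z|+O(1)$ at $z_v$. On $\partial B_v$ we have $\mu\geq7$, and (T3) and Lemma~\ref{lem:plus} give
\[
K_0(\mu)<\tfrac12e^{-\mu}\leq\eta_v\cdot\tfrac12e^{-\mu/2}\leq\eta_v\nu_+ .
\]
Define $u_v=K_0(\mu)$ on $B_v$ and $u_v=\min\{K_0(\mu),\eta_v\nu_+\}$ outside $B_v$. This is a positive supersolution of $\Delta u=u$. The positive part of $y-\sum u_v$ is subharmonic away from $Z_m$, bounded, and zero on $\partial\Omega_m$. Hence $y\leq\sum u_v$. Each tower has at most $11$ moves, so $\sum\eta_v\leq1/2$. This proves \eqref{eq:pos}.

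\medskip
\emph{Step 2: the period problem.} Set the parameters of the towers $U_j$, $j>m$, equal to zero. By Proposition~\ref{prop:tower}(a), $b\mapsto b-\tilde b$ is a continuous self-map of the product of the remaining balls. At a fixed point, given by Brouwer's theorem, we have $\tilde b=0$. Thus the loops of the first $m$ towers have trivial holonomy.

Let $m\to\infty$. Along a subsequence the fixed points converge to some $b$, and by Lemma~\ref{lem:decay}(ii) the solutions converge to a solution $\omega$ for $W_b$ on $M$. It has sign $\sigma_v$ at each $z_v$ and satisfies \eqref{eq:pos}. Its holonomy is trivial by (iii). So $X=(F,t)$ is defined on $M$.

The immersion $X$ is complete. Indeed, a divergent path meeting only finitely many $B_v$ has infinite length by \eqref{eq:pos} and Theorem~\ref{th:wan}. A path meeting infinitely many of them crosses infinitely many of the bands $R-2\leq|s|\leq R+2$.

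\medskip
\emph{Step 3: embeddedness.} Proposition~\ref{prop:tower}(b) gives a locally finite family of closed regions $\Sigma_j\subset U_j$. Let $D$ be a component of $M-\bigcup\Sigma_j$. By \eqref{eq:pos}, $\nu>0$ on the $1$-neighborhood of $D$. This gives the curvature bound on $D$. By Lemma~\ref{lem:convex}, $X(D)$ is a graph over a convex domain.

Let $c=c_p$ be a component of $\partial D$. The line $|s|=R+2$ of its sheet separates the strip of $D$ adjacent to $c$ from the rest of $D$. Take $x\in c$, and $x'\in\overline D$ outside the closure of this strip. Approximate both by points of $D$ and lift the segment between their images. We see that the segment from $F(x)$ to $F(x')$ passes within $1/100$ of $n_p(2)$. Since $F(x)$ is within $1/50$ of $n_p(0)$, this segment has length at least $1.9$ and enters $\Pi_p$ at an angle less than $1/10$ with the normal to $\ell_p$.

This has two consequences. First, $F(D)$ lies in the interior of $\Pi_p$. Second, let $x'$ lie on another component of $\partial D$, with geodesic $\ell'$ and half-plane $\Pi'$. Then the same angle estimate holds at $F(x')$, and hyperbolic trigonometry gives
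\[
\cosh\dist(\ell_p,\ell')\geq\cos^2(1/10)\cosh(1.9)-\sin^2(1/10)>\cosh1 .
\]
So the complements of $\Pi_p$ and $\Pi'$ are at distance greater than $1$.

Call the regions $\Sigma_j$ and the domains $D$ \emph{pieces}. Two different pieces are joined by a chain $Y_0,\ldots,Y_k$ of distinct pieces in which $Y_{i-1}$ and $Y_i$ share a boundary curve. The geodesic of that curve bounds a closed half-plane $\Pi^i$ containing $F(Y_i)$, while $F(Y_{i-1})$ lies on the other side. Moreover, $\Pi^{i+1}$ lies in the interior of $\Pi^i$. This follows from the previous paragraph if $Y_i$ is a domain $D$, and from Proposition~\ref{prop:tower}(b) otherwise. Hence $F(Y_0)\cap F(Y_k)=\emptyset$; for $k=1$ we use that $F(D)$ lies in an open half-plane. Since $X$ is injective on each piece, it is injective.

\medskip
\emph{Step 4: properness.} Let $\Theta_j\supset F(\Sigma_j)$ be the complement of the open half-planes of the $j$-th tower. By Step 3, the sets $\Theta_j$ are at mutual distance at least $1$. So a disk $\mathbb B\subset\htwo$ meets only finitely many of them. If $\mathbb B$ meets $F(D)$ and the image of another piece, then it meets $\Theta_j$ for some $\Sigma_j$ adjacent to $D$. Each $\Sigma_j$ has finitely many neighbors. Thus $\mathbb B$ meets the images of only finitely many pieces.

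The function $t$ is proper on each $U_j\cap\{|s|\leq R+2\}$. Suppose $X$ is not proper. By completeness, some $D$ then contains infinitely many disjoint intrinsic disks of radius $1/2$ which are mapped into a fixed set $\mathbb B\times[-a,a]$. By the curvature bound, their areas are bounded away from zero. But a minimal graph over a convex domain has area at most $|\mathbb B|+a|\partial\mathbb B|$ in this set. To see this, multiply the minimal graph equation by the height truncated to $[-a,a]$, and integrate by parts over relatively compact convex subdomains of $\mathbb B\cap F(D)$. This contradiction finishes the proof.
\end{proof}

\subsection{Construction of the holomorphic functions}\label{sub:functions}

The critical points required by (T3) will be obtained by splitting a critical point of high order. Fix $\delta\leq\delta_0/20$ with $1/\delta\in\mathbb N$. Start with the branched covering $z\mapsto z^2$. From each point lying over one of the values
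\[
\pm1+i\delta k,\qquad k\in\mathbb Z,\quad |k|\leq\delta^{-2},
\]
cut along the horizontal half-line going away from the imaginary axis, and glue in a copy of $\C$ cut along the same half-line. The result is a simply connected finite branched covering of $\C$. Hence it is given by a polynomial, which we normalize as
\[
P(z)=z^d+\sum_{k=2}^{d-1}c_kz^k,
\]
with the original critical point at $0$.

The component $V$ of $\{|\re P|<1\}$ containing $0$ is a double cover of the strip. The four arcs of $\{\re P=0\}$ in $V$ go to infinity in the directions of four distinct half-lines $L_1,\ldots,L_4$, on which $z^d/i$ is alternately positive and negative. Let
\[
B=V\cap\{|\re P|\leq1-4\delta,\ |\im P|\leq1/\delta\}.
\]
On the vertical sides of $B$, the distance to $Z(P)$ is at most $5\delta$ and $|P|\geq1/2$. On the horizontal sides, it is at most $1$ and $|P|\geq1/\delta$. Therefore
\begin{equation}\label{eq:fence}
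\dist_P(\cdot,Z(P))\leq\tfrac12\delta_0|P|\quad\mbox{on }\partial B.
\end{equation}

\begin{definition}
A \emph{skeleton} of a meromorphic function $w$ is an embedded copy of $\Gamma_2$ or $\Gamma_3$ on which $w=it$, with the following properties. Its rays end at poles of $w$, and $dw\neq0$ on its open edges. Around each vertex $v$ there is a coordinate $z$ in which $w=it_v+z^d$ and the four edges are $L_1,\ldots,L_4$, in the cyclic order they have in $S_n$.
\end{definition}

\begin{lemma}\label{lem:unfold}
Let $\Gamma$ be a finite union of disjoint skeletons of $w$. For each vertex $v$ and $0\leq k<d$, let $g_{v,k}$ be a meromorphic function which equals $z^k+O(z^{k+1})$ at $v$ and $O(z^d)$ at the other vertices, and which is $O(w)$ at the ends of the rays. Let $N$ be an open set on which all these functions are holomorphic, containing $\Gamma$ and a sector around the end of each ray. Put
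\[
w_\rho=w+\sum_v\sum_{k=2}^{d-1}c_k\rho^{1-k/d}g_{v,k}.
\]
If $\rho>0$ is small and then $T$ is large, every function
\begin{equation}\label{eq:W}
W=Tw_\rho+\sum_v(a_v+b_v)g_{v,0}+f,
\end{equation}
with $|b_v|\leq1$, $f$ holomorphic on $N$ and $|f|\leq\ve/2$, has disjoint admissible towers in $N$ of size $T$ and parameter $b$. There is one for each skeleton, with the same loops up to homotopy. They satisfy condition (ii) of Proposition~\ref{prop:main} as $(b,f)$ varies.
\end{lemma}

\begin{proof}
For an edge $\gamma$, let $I_\gamma$ be its open interval of heights, and let $m(t)$ be the distance from $t$ to the finite endpoints of $I_\gamma$. For a small $\kappa>0$, the inverse of $w$ along $\gamma$ extends to $\{t\in I_\gamma,\ |s|<\kappa m(t)\}$, and the images of these branches are disjoint subsets of $N$. On them $|g_{v,k}|\leq C(m^{k/d}+m)$. Hence
\[
|w_\rho-w|\leq C\big((\rho/m)^{1/d}+\rho^{1/d}\big)m\qquad\mbox{where }m\geq\rho .
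\]
Fix a large $L\geq\max\{2/\kappa,1/\delta\}$. By Rouch\'e's theorem, for small $\rho$ the function $w_\rho$ has a nearby inverse branch on $\{m\geq L\rho,\ |s|\leq\kappa m/2\}$. This set contains the points with $t\in I_\gamma$ and $m\geq L\rho$ of the domain
\[
\Lambda_\rho=\{|s|<(1-\delta)\rho\max\{1,|t|\}\}.
\]

At a vertex $v$ we have $\rho^{-1}\big(w_\rho(\rho^{1/d}z)-it_v\big)\to P(z)$ locally uniformly as $\rho\to0$. So a neighborhood of $v$ is a double cover of $\Lambda_\rho\cap\{|t-t_v|<2L\rho\}$, branched only at $v$. Since $L$ is large and the arms of $V$ follow the $L_i$, its four arms continue into the four branches found above. These pieces form disjoint towers $U_\rho$ of $w_\rho$ over $\Lambda_\rho$. Let $B_v$ be the part of the double cover where $|\re w_\rho|\leq(1-4\delta)\rho$ and $|\im w_\rho-t_v|\leq\rho/\delta$. By \eqref{eq:fence} and Hurwitz's theorem, for small $\rho$,
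\[
\dist_{w_\rho}(\cdot,Z(w_\rho))\leq\tfrac34\delta_0|w_\rho-it_v|\quad\mbox{on }\partial B_v,
\]
using only paths in a small neighborhood of $v$.

Now fix $\rho$. On $U_\rho$ and near the vertices we have
\[
|W/T-w_\rho|\leq CT^{-1}\max\{1,|w_\rho|\},
\]
uniformly in $b$ and $f$. Apply Rouch\'e's theorem and Cauchy's estimates along the linear homotopy from $w_\rho$ to $W/T$. For large $T$, they show that $U_\rho$ contains a tower of $W$ over $\{|s|<(1-2\delta)\rho\max\{T,|t|\}\}$. Its critical points $z_v$ are within $O(1/T)$ of the vertices, so
\[
W(z_v)=iTt_v+a_v+b_v+f(v)+O(1/T).
\]
This gives (T2). With $R=(1-3\delta)\rho T$, condition (T1) holds for large $T$, and so does (T3), by Hurwitz's theorem again. Finally, the sets $B_v$ are fixed, and the part $\{|t|<T\}$ of each tower lies in a fixed compact subset of $U_\rho$.
\end{proof}

To produce skeletons, we start from an abstract one. Take a disk with the function $it_v+z^d$ for each vertex of $\Gamma_n$, and a disk with the function $1/z$ for the end of each ray. Join them by thin neighborhoods in $\C$ of the vertical segments corresponding to the edges. This gives a Riemann surface $\mathcal N_n$ and a meromorphic function $w_0$ which has $\Gamma_n$ as a skeleton, with rays ending at distinct simple poles. We need two facts.
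\begin{itemize}
\item[(S1)] \emph{Consider a smooth embedding of the compact graph $\overline\Gamma_n$ into an open Riemann surface which preserves the cyclic orders at the vertices. After a small deformation, fixing the endpoints and $C^1$-small near them, it extends to a holomorphic embedding of a neighborhood of $\overline\Gamma_n$ in $\mathcal N_n$.}

Indeed, first make it the restriction of a conformal embedding on small disks around the vertices and endpoints. Then apply Theorem~\ref{th:approx}(ii). The resulting map is injective with nonzero derivative on $\overline\Gamma_n$, hence on a neighborhood.

\item[(S2)] \emph{Suppose $w-w_0$ is holomorphic and small enough on a fixed neighborhood of $\overline\Gamma_n$, and is $O(z^{d+1})$ at the vertices. Then $w=w_0\circ\psi$, where $\psi$ is a holomorphic map close to the identity which fixes the vertices and poles. The same holds near $\Gamma_n^0$.}

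Indeed, take $\psi(z)=z\big(1+(w-w_0)/z^d\big)^{1/d}$ near the vertices, and use the local inverse of $w_0$ elsewhere.
\end{itemize}

\subsection{End of the proof}\label{sub:end}

A vertical plane and a horizontal catenoid~\cite{MoR,P} settle the cases $M=\C$ and $M=\C-\{0\}$. So assume that $M$ is covered by the disk. Let $\overline M$ be its compactification, with genus $g$ and $k$ punctures. Topologically, $M$ is obtained by adding an open collar to the boundary connected sum of $g$ copies of $S_3^0$ and $k-1$ copies of $S_2^0$. This gives disjoint copies of $\Gamma_3^0$ and $\Gamma_2^0$ in $M$ whose loops normally generate $\pi_1(M)$. Every component of their complement in $\overline M$ contains a puncture. By (S1), we may assume that $w_0$ is defined near them.

All the functions below are meromorphic on $\overline M$ and holomorphic on $M$. By Theorem~\ref{th:approx}(i), choose $w$ as in (S2), and functions $g_{v,k}$ with the jets required in Lemma~\ref{lem:unfold}. Choose also $f_1,f_2$ which are $O(z^{d+1})$ at all the vertices and have no other common zero in $M$. After adding to $w$ a small multiple of a further function which is $O(z^{d+1})$ at the vertices, we may assume that at each puncture $w$ has a pole, of higher order than those of $f_1$, $f_2$ and the $g_{v,k}$.

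Take a linear combination $h$ of $f_1,f_2$ such that $\re h(c)\neq0$ at every critical point $c\in M$ of $w$ other than the vertices. For small $\lambda>0$, each critical point of $w+\lambda h$ other than the vertices is close to some such $c$, and has critical value $w(c)+\lambda h(c)+o(\lambda)$. Replacing $w$ by $w+\lambda h$, we may therefore assume that the vertices are the only critical points with imaginary critical value.

By (S2), we have $w=it$ on small deformations of our graphs. Prolong their truncated rays by lifting the imaginary axis. The lifts meet no critical point, so they stay disjoint and end at punctures. We obtain disjoint skeletons of $w$. Lemma~\ref{lem:unfold}, with $N=M$, $f=0$ and $T$ large, gives a family $W_b$ as in Proposition~\ref{prop:main}. Hence we get a proper conformal minimal embedding of $M$.

The corresponding function $W$ has finite degree and a pole at each puncture. By Lemma~\ref{lem:decay}(i), $|\omega|+|\nabla\omega|\leq Ce^{-|W|/4}$ near the punctures. By \eqref{eq:K} the total curvature is finite. This proves Theorem~\ref{th:finite}.\qed

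\section{Proof of Theorem~\ref{th:general}: the general case}

A horizontal slice realizes the disk, and $\C$ and $\C-\{0\}$ have been treated above. So we assume that $M$ is covered by the disk and is not simply connected. We construct each tower separately on a closed subset of $M$, and then combine them by Scheinberg's theorem.

\subsection{Construction of the closed sets}

By~\cite{FMM}, $M$ has an exhaustion by smooth compact domains $M_0\subset M_1\subset\cdots$ of the following kind. The domain $M_0$ is a disk. Each $M_j$ is obtained by joining a copy of $S_2^0$ or $S_3^0$ to $M_{j-1}$ with a band, and then adding a collar. If $M$ has finite topology, only collars are added from some stage on.

The $j$-th copy contains a graph $\Gamma_n^0$, whose truncated rays end on its boundary. Prolong these rays radially through all the successive collars, attaching each band away from the rays. We get disjoint properly embedded copies of $\Gamma_2$ or $\Gamma_3$. Their loops normally generate $\pi_1(M)$, by van Kampen's theorem. Let $E_j$ be thin, pairwise disjoint, closed regular neighborhoods of these graphs, with real analytic boundary and with $E_j\cap M_{j-1}=\emptyset$. They form a locally finite family. Put $E=\bigcup E_j$.

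Every point of $M-E$ can be joined to infinity within $M-E$, by moving to a collar and then outwards. The same holds for $M-(E\cup M_i)$, for every $i$. So the complements of $E$ and of each $E\cup M_i$ in the one-point compactification are connected and locally connected. The components of each of these sets form a locally finite family of subsurfaces of finite topology, so they have disjoint neighborhoods of finite genus. Hence Theorem~\ref{th:approx}(iii) applies to $E$ and to each $E\cup M_i$.

\subsection{Construction of the functions}

Fix $j$ and double $E_j$ across its boundary. The double has one annular end for each ray. Such an end is conformal to $\{r_0<|\zeta|<1\}$, with $r_0\geq0$ and with infinity at $|\zeta|=r_0$. We can arrange that the reflection of the double is $\zeta\mapsto\bar\zeta$ and that $E_j$ is the upper half. Filling in the disks $|\zeta|\leq r_0$ gives a compact Riemann surface $\widehat E_j$. Since $\partial E_j$ is analytic, a neighborhood of $E_j$ in $M$ is identified with a neighborhood of $E_j$ in the double.

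Reroute each ray inside $E_j$ so that it ends at $\zeta=ir_0$ along the imaginary axis. The interior of $E_j$ contains a sector around this end. The resulting copy of $\overline\Gamma_n$ has connected complement in $\widehat E_j$. Remove a point from the interior of the mirror half, and apply (S1), Theorem~\ref{th:approx}(i) and (S2). We get a meromorphic function $w$ on $\widehat E_j$ with a skeleton in the interior of $E_j$. Its only poles are the ends of the rays and possibly the removed point. Choose the functions $g_{v,k}$ with poles only at the removed point. All these functions are holomorphic near $E_j$ in $M$.

Apply Lemma~\ref{lem:unfold} with $N$ the interior of $E_j$. Call $w_j$ the resulting function $w_\rho$, and take the size $T_j\geq T_0$ so large that $e^{-\sqrt{T_j}/2}\leq2^{-j}/22$.

By Theorem~\ref{th:approx}(iii) there is a holomorphic function $W_0$ on $M$ such that
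\[
\Big|W_0-T_jw_j-\sum_va_vg_{v,0}\Big|\leq\ve/4\quad\mbox{on }E_j,\mbox{ for every }j,
\]
where $v$ runs over the vertices of the $j$-th skeleton. For each active vertex $v$ of that skeleton, the same theorem gives a holomorphic function $h_v$ on $M$ with
\[
|h_v-g_{v,0}|\leq\frac{2^{-j}\ve}{24}\ \mbox{ on }E_j,\qquad
|h_v|\leq\frac{2^{-j}\ve}{24}\ \mbox{ on }(E-E_j)\cup M_{j-1}.
\]
Each skeleton has at most six active vertices. Hence the series
\[
W_b=W_0+\sum_{v\ \mathrm{active}}b_vh_v
\]
converges locally uniformly on $M$, uniformly in $b$, and defines a continuous family. On each $E_j$ it has the form \eqref{eq:W}, with $|f|\leq\ve/4+\ve/4$. By Lemma~\ref{lem:unfold}, the family $W_b$ satisfies all the hypotheses of Proposition~\ref{prop:main}, with $U_j\subset E_j$. This proves Theorem~\ref{th:general}.\qed

\begin{thebibliography}{99}

\bibitem{AL} A. Alarc\'on and F. J. L\'opez, \emph{Minimal surfaces in $\R^3$ properly projecting into $\R^2$}, J. Differential Geom. 90 (2012).

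\bibitem{CM} J. Castro-Infantes and J. M. Manzano, \emph{Genus one minimal $k$-noids and saddle towers in $\htwo\times\R$}, arXiv:2001.07028.

\bibitem{CR} J. Castro-Infantes and M. Rodr\'\i guez, \emph{Minimal surfaces in $\htwo\times\R$ with finite total curvature and embedded ends}, arXiv:2609.07885.

\bibitem{CoR} P. Collin and H. Rosenberg, \emph{Construction of harmonic diffeomorphisms and minimal graphs}, Ann. of Math. 172 (2010).

\bibitem{Cos} B. Coskunuzer, \emph{Minimal surfaces with arbitrary topology in $\htwo\times\R$}, Algebr. Geom. Topol. 21 (2021).

\bibitem{FMM} L. Ferrer, F. Mart\'\i n and W. H. Meeks III, \emph{Existence of proper minimal surfaces of arbitrary topological type}, Adv. Math. 231 (2012).

\bibitem{FFW} J. E. Forn\ae ss, F. Forstneri\v c and E. F. Wold, \emph{Holomorphic approximation: the legacy of Weierstrass, Runge, Oka-Weil, and Mergelyan}, in Advancements in Complex Analysis, Springer, 2020.

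\bibitem{HTTW} Z.-C. Han, L.-F. Tam, A. Treibergs and T. Wan, \emph{Harmonic maps from the complex plane into surfaces with nonpositive curvature}, Comm. Anal. Geom. 3 (1995).

\bibitem{H} L. Hauswirth, \emph{Minimal surfaces of Riemann type in three-dimensional product manifolds}, Pacific J. Math. 224 (2006).

\bibitem{HR} L. Hauswirth and H. Rosenberg, \emph{Minimal surfaces of finite total curvature in $\mathbb H\times\R$}, Mat. Contemp. 31 (2006).

\bibitem{HRS} L. Hauswirth, H. Rosenberg and J. Spruck, \emph{On complete mean curvature $1/2$ surfaces in $\htwo\times\R$}, Comm. Anal. Geom. 16 (2008).

\bibitem{HST} L. Hauswirth, R. Sa Earp and E. Toubiana, \emph{Associate and conjugate minimal immersions in $M\times\R$}, Tohoku Math. J. 60 (2008).

\bibitem{Hu} A. C. Huang, \emph{Harmonic maps of punctured surfaces to the hyperbolic plane}, arXiv:1605.07715.

\bibitem{LLX} Q. Li, J. Liu and Y. Xu, \emph{Harmonic maps from punctured Riemann surfaces to the hyperbolic plane with prescribed Scherk asymptotics}, arXiv:2609.18297.

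\bibitem{LM} Q. Li and T. Mochizuki, \emph{Complete solutions of Toda equations and cyclic Higgs bundles over non-compact surfaces}, arXiv:2010.05401.

\bibitem{MMR} F. Mart\'\i n, R. Mazzeo and M. M. Rodr\'\i guez, \emph{Minimal surfaces with positive genus and finite total curvature in $\htwo\times\R$}, Geom. Topol. 18 (2014).

\bibitem{MR} F. Mart\'\i n and M. M. Rodr\'\i guez, \emph{Non-simply connected minimal planar domains in $\htwo\times\R$}, Trans. Amer. Math. Soc. 365 (2013).

\bibitem{MPR} W. H. Meeks III, J. P\'erez and A. Ros, \emph{Properly embedded minimal planar domains}, Ann. of Math. 181 (2015).

\bibitem{MoR} F. Morabito and M. M. Rodr\'\i guez, \emph{Saddle towers and minimal $k$-noids in $\htwo\times\R$}, J. Inst. Math. Jussieu 11 (2012).

\bibitem{P} J. Pyo, \emph{New complete embedded minimal surfaces in $\htwo\times\R$}, Ann. Global Anal. Geom. 40 (2011).

\bibitem{R} M. M. Rodr\'\i guez, \emph{Minimal surfaces with limit ends in $\htwo\times\R$}, arXiv:1009.3524.

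\bibitem{RST} H. Rosenberg, R. Souam and E. Toubiana, \emph{General curvature estimates for stable $H$-surfaces in 3-manifolds and applications}, J. Differential Geom. 84 (2010).

\bibitem{Roy} H. L. Royden, \emph{Function theory on compact Riemann surfaces}, J. Analyse Math. 18 (1967).

\bibitem{Sch} S. Scheinberg, \emph{Uniform approximation by functions analytic on a Riemann surface}, Ann. of Math. 108 (1978).

\bibitem{Wan} T. Y.-H. Wan, \emph{Constant mean curvature surface, harmonic maps, and universal Teichm\"uller space}, J. Differential Geom. 35 (1992).

\bibitem{WA} T. Y.-H. Wan and T. K.-K. Au, \emph{Parabolic constant mean curvature spacelike surfaces}, Proc. Amer. Math. Soc. 120 (1994).

\bibitem{Y} S.-T. Yau, \emph{A general Schwarz lemma for K\"ahler manifolds}, Amer. J. Math. 100 (1978).

\end{thebibliography}

\end{document}
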